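# A bounded number of perfect matchings covers every bridgeless cubic graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is an absolute constant $c$ such that the edges of every bridgeless cubic graph can be covered by $c$ perfect matchings. This is the weak form of the Berge–Fulkerson conjecture. The best previous bound was logarithmic in the number of vertices. More generally, every $r$-graph is covered by a number of perfect matchings that depends only on $r$.

## 1. Introduction

The *perfect matching index* of a graph is the least number of perfect matchings covering its edges. Berge conjectured that it is at most five for every bridgeless cubic graph. This is equivalent to the Berge–Fulkerson conjecture [16]. Máčajová and Škoviera [15] construct many graphs that need at least five, and point out that no constant upper bound is known. The existence of such a bound is itself a well-known conjecture, as is the weaker statement that a fixed number of perfect matchings can be chosen with empty intersection (see [6]).

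The best general bound is due to Mazzuoccolo [17], building on Kaiser, Král' and Norine [10]: $t$ perfect matchings suffice if there are fewer than $2^t/\sqrt t$ edges. Constant bounds are known for special classes, such as claw-free graphs [20] and graphs of colouring defect 3 [11].

An *$r$-graph* is an $r$-regular loopless multigraph in which at least $r$ edges leave every vertex set of odd size [19]. The 3-graphs are the bridgeless cubic graphs. Jin and Steffen [9] bound the fraction of the edges of an $r$-graph that a fixed number of perfect matchings can cover. Lai, Li and Yan [12] obtain covers of size $O(r)$ for dense simple $r$-graphs, and record in November 2026 that boundedness is open even for $r=3$.

**Theorem 1.** *For every $r\ge3$ there is a constant $c(r)$ such that the edge set of every $r$-graph is the union of at most $c(r)$ perfect matchings. In particular, the perfect matching index of bridgeless cubic graphs is bounded by an absolute constant.*

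A covering family has empty intersection, so Theorem 1 settles both bounded conjectures above. Our constant is of tower type. Berge's value five remains open.

**Outline.** After eliminating nontrivial odd cuts of size $r$, we decompose the graph along small cuts into a tree. At each node, all but boundedly many children are *far*, meaning that their surroundings are well connected (Section 4). The edges assigned to a far node fall into boundedly many types, and each type can be replaced by one representative (Section 5). For the representatives at one depth, we deform the vector $(1/r,\dots,1/r)$ into boundedly many points of the perfect matching polytope, so that each representative gets value 1 in one of them (Section 6). Finally, representatives at very different depths do not interfere (Sections 7 and 8).

## 2. Notation and tools

Fix $r\ge3$. *Bounded* always means bounded in terms of $r$ alone.

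For a vertex set $U$, let $E(U)$ be the set of edges with both ends in $U$, let $\delta(U)$ be the set with exactly one end in $U$, and put $d(U)=|\delta(U)|$. An edge of $\delta(U)$ has an *inner* and an *outer* end. An edge *touches* $U$ if it has an end in $U$. We call $U$ *connected* if it induces a connected graph. A *bond* is a minimal nonempty cut. Its two *sides* are connected and partition a component. Every cut is a disjoint union of bonds.

Besides the theorems of Tutte (perfect matchings), Menger, Hoffman (circulations) and Ramsey, we use three facts.

**Edmonds' theorem** [5]. The convex hull $P(G)$ of the perfect matchings of $G$ is given by $x\ge0$, $x(\delta(v))=1$ for all vertices $v$, and $x(\delta(U))\ge1$ for all odd $U$. For connected $G$ of even order, it suffices to check the last condition on bonds with odd sides (*odd bonds*).

**Important cuts** ([2, 18]; see [3, Chapter 8]). Let $X\subseteq Q\subsetneq V(G)$, with $X$ and $G$ connected. Among the connected sets $B$ with $X\subseteq B\subseteq Q$ and $d(B)\le k$, at most $4^k$ are inclusion-maximal.

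**Lemma 2** (Chekuri and Shepherd [1]). *For every $k$, every graph has $k$ subgraphs, with each edge in at most two of them, such that any two vertices joined by $k$ edge-disjoint paths are connected in each subgraph.*

*Proof.* After doubling the edges, it suffices to show that a graph with even degrees has $k$ edge-disjoint subgraphs, each connecting all $2k$-edge-connected pairs. Discard loops and use induction on the order. If a vertex has degree less than $2k$, split it off completely while preserving the local edge-connectivities between the other vertices [13]. Otherwise $|E|\ge k|V|$, so by the Tutte–Nash-Williams theorem some subgraph on at least two vertices has $k$ edge-disjoint spanning trees. Contract it. ∎

**The double cover.** The bipartite double cover $H$ of $G$ has vertices $(v,0)$ and $(v,1)$. An edge $uv$ has two *lifts*, $(u,0)(v,1)$ and $(v,0)(u,1)$, which we orient from sheet 0 to sheet 1. Write $\tilde U=U\times\{0,1\}$. If $U$ is connected, then $H[\tilde U]$ consists of two copies of $G[U]$ when $G[U]$ is bipartite, and is connected otherwise.

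For a walk $P$ in $H$, define $[P]\in\mathbb Z^{E(G)}$ by counting $+1$ for each forward traversal of a lift and $-1$ for each backward traversal. If $P$ is closed, then $[P]$ sums to zero at every vertex of $G$.

**Constants.** Put $\Phi(k)=k4^k$, and define
$$\varepsilon=\frac1{6r(r+1)},\qquad J=\frac{3r^2}{\varepsilon^2},\qquad s_0=2r,\qquad k_i=4J\Phi(s_i),\qquad s_{i+1}=\Phi(s_i)+k_i,$$
$$s=r\bigl(\Phi(s_J)+2r+2\bigr),\qquad b=\Phi(s),\qquad T=6b/\varepsilon,$$
$$p=4(T+4b),\qquad q=p^2,\qquad L=3p(r+1)(r+2)+2 .$$
Before Section 6, it matters only that $p\ge r$ is bounded and $q=p^2$.

## 3. Reduction to strict $r$-graphs

A connected $r$-graph is *strict* if $d(U)>r$ for every odd $U$ with $1<|U|<|V|-1$. By parity, $d(U)\ge r+2$ for these sets. The constant vector $1/r$ then lies in the relative interior of $P(G)$.

**Theorem 3.** *There is a bounded $n_0$ such that, for every strict $r$-graph and every edge $a$, some $n_0$ perfect matchings containing $a$ cover all edges that lie in a perfect matching together with $a$.*

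*Proof of Theorem 1 from Theorem 3.* Put $t_1=1$, $t_{j+1}=n_0(t_j+r)$ and $m=rt_r$. A sequence of $m$ edges of $\delta(v)$ is *rich* if every nonempty $B\subseteq\delta(v)$ contains at least $t_{|B|}$ of its terms. Rich sequences exist, and they contain every edge of $\delta(v)$. So it suffices to prove the following by induction on the order.

> For a connected $r$-graph, a vertex $v_0$ and a rich sequence $(a_i)$ at $v_0$, there are perfect matchings $M_i\ni a_i$ that induce a rich sequence at every vertex.

Suppose that $U\not\ni v_0$ is odd, $1<|U|<|V|-1$ and $d(U)=r$. Contracting either $U$ or its complement gives a smaller $r$-graph. Apply induction with $U$ contracted, obtaining a rich sequence on $\delta(U)$. Apply induction to this sequence with the complement contracted, and glue the matchings.

Now let the graph be strict. For each $a\in\delta(v_0)$, distribute the indices $i$ with $a_i=a$ as evenly as possible among the $n_0$ matchings of Theorem 3. Given a nonempty $B\subseteq\delta(v)$, let $A$ be the set of edges of $\delta(v_0)$ that lie in a perfect matching meeting $B$. Every perfect matching $M$ satisfies $|M\cap B|\le|M\cap A|$. Evaluating at $1/r$ gives $|B|\le|A|$.

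If $|B|=|A|$, equality holds for every $M$, because $1/r$ is relatively interior. So at least $t_{|B|}$ of the $M_i$ meet $B$. If $|B|<|A|$, at least $t_{|B|+1}/n_0-r=t_{|B|}$ of them do. ∎

For the rest of the paper, $G=(V,E)$ is a strict $r$-graph, $a$ is an edge, and $v_0$ is an end of $a$.

## 4. A tree of small cuts

The construction below is in the spirit of the unbreakable decompositions of [4].

The set $V\setminus\{v_0\}$ is connected, since an odd component of it receives all $r$ edges at $v_0$. It is the root of a tree whose *nodes* are connected sets $W$ with $d(W)\le p$. If $|W|>1$, partition $W$ into at least two connected sets with $d\le p$, using as few parts as possible. The parts are the *children* of $W$. Such a partition exists, because singletons are allowed.

Two children of $W$ are *adjacent* if an edge joins them. This defines a connected graph of maximum degree at most $p$, in which we measure distances between children. When a node $W$ is under discussion, a subset of $W$ is *small* if it meets at most $q$ children.

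**Lemma 4.** *Let $W$ be a node.*

(a) *A connected union $U\ne W$ of children with $d(U)\le p$ is a single child.*

(b) *If $U\subseteq W$ is joined to $W\setminus U$ by at most $p/2$ edges, then $U$ or $W\setminus U$ is small.*

*Proof.* Part (a) follows from minimality.

For (b), assume that $U\neq W$ and that at most half of $\delta(W)$ touches $U$. Then $d(U)\le p$. At most $p/2$ children are *split*, meaning that they meet both $U$ and $W\setminus U$. Obtain $U'$ from $U$ by deleting the vertices of some split children, chosen to minimise $d(U')$. For each split child $Y$ meeting $U'$, the inequality
$$d(U')+d(Y)\ge d(U'\setminus Y)+d(Y\setminus U')$$
gives $d(Y\setminus U')\le p$.

Suppose that $U$ contains $k\ge1$ whole children. Partition $W$ into the components of $U'$, the components of these sets $Y\setminus U'$, and the children disjoint from $U'$. A subset of $W$ with $d\le p$ has at most $p$ components, each with $d\le p$. Minimality therefore gives $k\le p+p^2/2$. So $U$ meets at most $k+p/2\le q$ children. ∎

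A child $Y$ of $W$ is *clear* if

1. no edge of $\delta(W)$ touches $Y$;
2. $W\setminus Y$ is connected;
3. $G[W\setminus Y]$ is bipartite only if $G[W]$ is.

If $Y$ is clear, each component of $H[\tilde W]$ meets $\tilde W\setminus\tilde Y$ in a connected set.

**Lemma 5.** *All but boundedly many children of a node are clear.*

*Proof.* Let $Y$ be at distance at least 2 from all children touched by $\delta(W)$. The values of $d$ on the components of $W\setminus Y$ sum to at most $2p$, so at most one of them exceeds $p$. By Lemma 4(a), each component with $d\le p$ is a child adjacent to $Y$, and so is not touched by $\delta(W)$. Adding these components to $Y$ gives a connected proper subset of $W$ with $d\le d(Y)$. By Lemma 4(a) again, there are no such components. Thus $Y$ satisfies conditions 1 and 2.

Suppose that $Y_1,\dots,Y_m$, with $m\ge2$, satisfy conditions 1 and 2 but not 3. Each $G[Y_i]$ is bipartite, as it lies in some $G[W\setminus Y_j]$. Hence $W$ has a 2-colouring whose monochromatic edges form a nonempty set $F_i\subseteq\delta(Y_i)$ with $|F_i|\le d(Y_i)/2$.

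If $m>2^p(1+p+p^2)$, there are $Y_i,Y_j$ at distance more than 2 whose colourings agree on the inner ends of $\delta(W)$. The set where the two colourings differ is a nonempty proper union of children, with boundary $F_i\cup F_j$. By Lemma 4(a), a component $K$ of this set is a single child. By the distance condition we may assume $\delta(K)\subseteq F_i\subsetneq\delta(Y_i)$. This is impossible, since $\delta(Y_i)$ is a bond of $G[W]$. ∎

The *ball* of a child $Y$ of $W$ is the union $Q$ of the children at distance at most $2p^3$ from $Y$. We call $Y$ *far* if the following hold.

* **(F1)** All children in $Q$ are clear, and $W\setminus Q$ is not small.
* **(F2)** If $U\subseteq\tilde W$ is joined to $\tilde W\setminus U$ by at most $p/4$ edges, and $Q^\circ$ is a component of $H[\tilde Q]$, then $Q^\circ\cap U$ or $Q^\circ\setminus U$ has small projection to $W$.

**Lemma 6.** *All but boundedly many children of a node are far.*

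*Proof.* We may assume that $W$ has more than $3q$ children outside every ball. Lemma 5 deals with (F1). In the rest of the proof, cuts are taken in $H[\tilde W]$.

Let $U\subseteq \tilde W$ have a cut of size at most $p/2$. For $j=0,1,2$, let $U_j$ be the set of vertices of $W$ with exactly $j$ lifts in $U$. Every edge between two of these sets has a lift in the cut. By Lemma 4(b), exactly one $U_j$ has small complement in $W$. Call this $j$ the *kind* of $U$. If the kind is 0 or 2, then $U$ or its complement has small projection.

If some set of kind 1 has a cut of size at most $p/4$, fix one such set $U^*$. For any such set $U$, the set $U'=U\triangle U^*$ has kind 0 or 2, because $U'_1$ meets at most $2q$ children. For all but boundedly many children, $H[\tilde Q]$ contains no edge of the cut of $U^*$. For these children, $U$ and $U'$ induce the same bipartition of each $Q^\circ$, which proves (F2). ∎

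## 5. Boundedly many types of edges

Assign to each edge $f$ an end $v(f)\ne v_0$. For a node $Y$, let $\mathcal R(Y)$ be the set of edges $f$ such that $v(f)$ lies in $Y$ but in no far node properly contained in $Y$. The sets $\mathcal R(Y)$, with $Y$ far or the root, partition $E$.

The *state* of a perfect matching $M$ at a node $W$ is $M\cap\delta(W)$. To *change $M$ inside $W$* is to replace it by a perfect matching $M'$ with $M\triangle M'\subseteq E(W)$. If $v(f)\in W$, we call $M$ *$f$-good at $W$* if it can be changed inside $W$ to contain $f$. This depends only on the state.

We use Tutte's theorem through labellings. For $\pi:W\to\{-1,0,1\}$, define the *weight* $w(uv)=\pi(u)+\pi(v)$ for $uv\in E(W)$. Every vector $x$ with all vertex sums equal to 1 satisfies
$$\sum_{v\in W}\pi(v)=\sum_{g\in E(W)}w(g)x_g+\sum_{g\in\delta(W)}\pi(\text{inner end of }g)\,x_g. \tag{1}$$
The *zero-components* of $\pi$ are the components of $G[\pi^{-1}(0)]$.

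The *labelling defined by $X\subseteq W$* is $1$ on $X$, is $-1$ on the isolated vertices of $G[W\setminus X]$, and is $0$ elsewhere. Its weight is 2 on $E(X)$, is 1 on the edges between $X$ and the zero-components, and is 0 on all other edges.

Call a non-root node $Y\ni v(f)$ *critical for $f$* if some perfect matching is $f$-good at the parent of $Y$ but not at $Y$.

**Lemma 7.** *Each edge $f$ has boundedly many critical nodes.*

*Proof.* Discard the at most $2r$ critical nodes $Y$ for which an edge at an end of $f$ lies inside the parent of $Y$ but not inside $Y$. Let the others be $Y_1\subset Y_2\subset\cdots$, with witnessing matchings $M_1,M_2,\dots$. Then $f$ and the $M_i$-edges at its ends lie in $E(Y_i)$.

Let $G_i$ be $G[Y_i]$ minus the inner ends of the state of $M_i$. This graph has a perfect matching, but none containing $f$. By Tutte's theorem and parity, some set $X$ containing both ends of $f$ leaves at least $|X|$ odd components in $G_i-X$. Then $M_i$ matches $X$ bijectively to these components.

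Let $\pi_i$ be the labelling of $Y_i$ defined by $X$ together with the deleted inner ends, and let $w_i$ be its weight. We have $w_i(f)=2$. The matching $M_i$ has no edge of weight 2, and at most one edge of weight 1 at each zero-component.

Let $c$ be the number of odd zero-components. By (1) for $M_i$, the sum of $\pi_i$ is at most $c+p$. Strictness, and (1) for $x=1/r$, give
$$(r+2)c-p\ \le\ \sum_g w_i(g)\ \le\ r(c+p)+p .$$
So $c$ is bounded, and hence so is the size of the support of $w_i$.

For $i<j$ and $g,g'\in\delta(Y_i)$, write $g\sim_{ij}g'$ if their outer ends lie in one component of $G[Y_j\setminus Y_i]$. Call a triple $i<j<k$ *tame* if

* $w_k$ vanishes on $E(Y_j)\setminus E(Y_i)$, and
* the relations $\sim_{ij}$ and $\sim_{ik}$ coincide.

A set of indices whose triples all fail the first condition is bounded, because the supports are bounded. The same holds for the second condition, because $\sim_{ij}$ increases with $j$. By Ramsey's theorem, it suffices to rule out a set of $2\cdot3^p+3$ indices whose triples are all tame.

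In such a set, choose $i<j<k<l<m$ so that $\pi_k$ and $\pi_m$ agree on the inner ends of $\delta(Y_i)$. Label $Y_l$ by $\pi=\pi_k$ on $Y_i$ and $\pi=\pi_m$ on $Y_l\setminus Y_i$. Its weight $w$ equals $w_k$ on $E(Y_i)$ and vanishes elsewhere.

Let $C$ be a zero-component of $\pi$. Since $\sim_{il}$ equals $\sim_{ij}$, any excursion outside $Y_i$ of a path in $C$ can be replaced by one using only edges of $E(Y_j)\setminus E(Y_i)$. There $w_k=0$, so $\pi_k$ is zero along the new excursion. Thus $C\cap Y_i$ lies in a single zero-component of $\pi_k$. It follows that $M_k$ has at most one edge with $w=1$ at $C$.

Change $M_k$ inside $Y_l$ to a matching $M'\ni f$. By parity, $M'$ has at least as many edges with $w=1$ at each $C$ as $M_k$ has. Also $w(f)=2$, while $M_k$ has no edge with $w=2$. So $M'$ has larger total weight than $M_k$. This contradicts (1), since they have the same state at $Y_l$. ∎

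**Lemma 8.** *For every node $Y$, the set $\mathcal R(Y)$ has a partition into boundedly many classes, called types, with the following property. If a perfect matching is $f$-good at $Y$, where $f\in\mathcal R(Y)$, then it can be changed inside $Y$ to contain the whole type of $f$.*

*Proof.* Fix a perfect matching $M$. We first find boundedly many changes of $M$ inside $Y$ that cover all $f\in\mathcal R(Y)$ for which $M$ is $f$-good at $Y$.

Start with $n$ copies of $M$. Process, from the top down, $Y$ and the nodes reached from it through children that are not far. At a node $W$, and for each state $\sigma$, list the pairs $(Y',\sigma')$ such that $Y'$ is a non-far child and some perfect matching has state $\sigma$ at $W$ and state $\sigma'$ at $Y'$. By Lemma 6 there are at most $\lambda$ pairs, with $\lambda$ bounded. Distribute the copies having state $\sigma$ evenly among these pairs, and change each copy inside $W$ to realise its pair. Later steps do not alter the states at the children of $W$.

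Follow the number $z$ of $f$-good copies from $Y$ down to the leaf $\{v(f)\}$. On passing to a non-critical child it does not decrease. On passing to a critical child it remains at least $z/\lambda-2^p$, since every $f$-good state at $W$ has an $f$-good pair for that child in its list. By Lemma 7, a bounded $n$ leaves a good copy at the leaf. This copy contains $f$.

Fix such a list of $n$ matchings for each state that occurs at $Y$. The type of $f$ records, for each state, the first position in its list at which $f$ occurs, if there is one. There are at most $(n+1)^{2^p}$ types, and they have the required property. ∎

## 6. Representatives at one depth

The *depth* of a node is the number of clear nodes containing it, itself included. Distinct clear nodes of equal depth are disjoint. Far nodes are clear.

**Proposition 9.** *Let $h\ge1$. Let $R$ be a set of edges $e\in\mathcal R(Y_e)$, where the $Y_e$ are distinct far nodes of depth $h$. Then $R$ can be partitioned into boundedly many sets $S$ with the following properties.*

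(a) *Some perfect matching contains $S\cup\{a\}$.*

(b) *If $W$ is a clear node of depth $h-L$, then every perfect matching can be changed inside $W$ to contain $S_W=\{e\in S:Y_e\subseteq W\}$.*

This section constructs the partition and proves (a). Several times we split $R$ into boundedly many parts and continue with an arbitrary part, which we again call $R$.

Let $W_e$ be the parent of $Y_e$ and $Q_e$ its ball. Balls belonging to different parents are disjoint, since they consist of different clear nodes of depth $h$. By greedy colouring within each parent, we may assume that **the balls $Q_e$ are pairwise disjoint**. By (F1), every edge touching $Q_e$ lies in $E(W_e)$.

### 6.1 A local solution

Fix $e\in R$. A *zone* is a connected subset of $Q_e$ containing both ends of $e$. A zone with $d\le p/2$ is small, by Lemma 4(b) and (F1). If a zone meets at most $2q$ children of $W_e$, then all its neighbours lie in $Q_e$.

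For $k\ge2r$, let $A(k)$ be the union of all zones with $d\le k$. It is a zone, and the bound on important cuts gives $d(A(k))\le\Phi(k)$. Put $A_i=A(s_i)$ for $0\le i\le J$.

**Lemma 10.** *Let $i<J$. If a bond of $H$ has an edge touching $\tilde A_i$ and at most $k_i$ edges not touching $\tilde A_i$, then all its edges touch $\tilde A_{i+1}$. If a bond of $G$ with at most $k_i/2$ edges has an edge touching $A_i$, then all its edges touch $A_{i+1}$.*

*Proof.* Let $\delta(U)$, with $U\subseteq V(H)$, be the bond in the first case and its full lift in the second. Choose an edge of it touching $\tilde A_i$, and let $Q^\circ$ be the component of $H[\tilde Q_e]$ containing this edge.

The set $(U\cap\tilde W_e)\setminus\tilde A_i$ sends at most $k_i+2\Phi(s_i)\le p/4$ edges to the rest of $\tilde W_e$. By (F2), after complementing $U$ if necessary, $(Q^\circ\cap U)\setminus\tilde A_i$ has small projection.

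Take the union of $A_i$ and the projection of $Q^\circ\cap U$, and let $B$ be its component containing $A_i$. This is a zone meeting at most $2q$ children. Each edge of $\delta(B)\setminus\delta(A_i)$ has a lift in $\delta(U)$ that does not touch $\tilde A_i$. Hence $d(B)\le s_{i+1}$, and so $B\subseteq A_{i+1}$.

The component of $H[U]$ containing an end of the chosen edge cannot leave $Q^\circ\cap\tilde B$. This component is a side of the bond in the first case, and projects onto a side in the second. ∎

**Lemma 11.** *There is a random perfect matching that always contains $e$, and that contains each edge not touching $A_J$ with probability within $2\varepsilon$ of $1/r$.*

*Proof.* Take a perfect matching $M\ni e$, with indicator $\chi$, and put $y=\chi-1/r$. Giving both lifts of each edge $g$ the value $y_g$ defines a circulation $\varphi$ on $H$ with $|\varphi|\le1$.

For each $i<J$ we claim that there is a circulation $\varphi_i$ such that

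* $\varphi_i=\varphi$ on the edges touching $\tilde A_i$;
* $|\varphi_i|\le1$ on the other edges touching $\tilde A_{i+1}$;
* $|\varphi_i|\le1/J$ on all remaining edges.

It suffices to check Hoffman's condition on bonds that have an edge touching $\tilde A_i$. If at most $k_i$ edges of the bond do not touch $\tilde A_i$, then by Lemma 10 the circulation $\varphi$ itself verifies the condition. Otherwise these edges have total capacity at least $k_i/J\ge4d(A_i)$. The prescribed edges of the bond carry net flow at most $4d(A_i)$ in absolute value: those in $\delta(\tilde A_i)$ carry at most $2d(A_i)$, and by conservation on one side within $\tilde A_i$, so do those inside $\tilde A_i$. This proves the claim.

Let $y^i_g$ be the mean of $\varphi_i$ on the two lifts of $g$, and put
$$x=\frac1r+\frac{1-\varepsilon}{J}\sum_{i<J}y^i .$$
All vertex sums of $x$ are 1. Let $\lambda_g$ be $(1-\varepsilon)/J$ times the number of $i<J$ such that $g$ touches $A_i$. Then
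$$\Bigl|x_g-\frac{1-\lambda_g}{r}-\lambda_g\chi_g\Bigr|\le\frac2J .$$
In particular $x_g\ge\varepsilon/(2r)$, so a bond with at least $2r/\varepsilon$ edges has $x$-value at least 1.

On a smaller bond, the $\lambda_g$ differ by at most $1/J$, by Lemma 10. Suppose that the bond is odd and neither side is a single vertex. If $\lambda$ is one of its values $\lambda_g$, then its $x$-value is at least
$$(1-\lambda)\frac{r+2}{r}+\lambda-\frac{2r}{\varepsilon}\cdot\frac3J\ \ge\ 1+\frac{2\varepsilon}r-\frac{2\varepsilon}r=1 .$$

Hence $x\in P(G)$. Moreover $x_e\ge1-\varepsilon$, and $|x_g-1/r|\le\varepsilon$ if $g$ does not touch $A_J$. Take a random perfect matching with mean $x$ and condition it to contain $e$. This changes every probability by at most $\varepsilon$. ∎

### 6.2 Routes and connectors

Write $A^e$ for the zone $A_J$ of $e$. Let $N_e$ be a maximal zone containing $A(s)$ subject to $d(N_e)\le b$. Adding its neighbours to a set multiplies $d$ by at most $r$. Therefore
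$$N_e\text{ contains every zone with }d\le\Phi(s_J)+2r+2,\text{ together with its neighbours.}\tag{2}$$
In particular, no edge of $\delta(N_e)$ touches $A^e$.

By maximality, every set between $N_e$ and $Q_e$ has $d\ge d(N_e)$. Menger's theorem gives $d(N_e)$ edge-disjoint paths from $N_e$ to $V\setminus Q_e$. We call them the *routes* of $e$. Each begins with its own edge of $\delta(N_e)$ and never returns to $N_e$.

On a route, let $z_0$ be the second vertex. It lies in a child at distance at most $q$ from $Y_e$. For $1\le\ell\le T$, let $z_\ell$ be the first vertex in a child at distance $(\ell+1)q$. The subpath from $z_{\ell-1}$ to $z_\ell$ is the *$\ell$-th segment*. It lies in $Q_e$ and is not small. Discard the part of the route after $z_T$.

Let $Z_e$ be the smallest clear node containing $W_e$, or the root if there is none. It has depth $h-1$, and any two of the $Z_e$ are equal or disjoint.

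Fix $\ell$. In $\bigcup_eH[\tilde Z_e]$, contract the lifts of all $\ell$-th segments. By (F2), two lifted $\ell$-th segments of $e$ in the same component of $H[\tilde Q_e]$ cannot be separated by $p/4$ or fewer edges. Apply Lemma 2 with $k=p/4=T+4b$, and add the contracted edges to each resulting subgraph.

For each $e$ and $\ell$, at most $4b$ of these subgraphs contain a lift of an edge of $\delta(N_e)$. Split $R$ so that these exceptional subgraphs are the same for all $e$. For each $\ell$, keep $T$ non-exceptional subgraphs and delete their edges inside the sets $\tilde N_e$. Call them the *connectors of index $\ell$*. There are $T^2$ connectors, with the following properties.

* **(C1)** No edge of a connector touches any $\tilde N_e$. Each edge of $H$ lies in at most $3T$ connectors.
* **(C2)** Let $Q^\circ$ be a component of $H[\tilde Q_e]$. In every connector of index $\ell$, the lifts in $Q^\circ$ of the $\ell$-th segments of $e$ lie in a single component, and this component lies in $\tilde Z_e$.

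The bound $3T$ holds because an edge is contracted for at most one index, and lies in at most two connectors of every other index.

### 6.3 Schedules

Fix $e$. A *local matching* is a set of edges touching $N_e$ that covers each vertex of $N_e$ exactly once. Its *pattern* is its intersection with $\delta(N_e)$. Let $\Omega$ be the set of patterns, and let $\Omega^+$ be the set of patterns of local matchings containing $e$.

Regard the outer ends of $\delta(N_e)$ as distinct leaves. Call two patterns *neighbours* if they differ in exactly two edges. Switching alternating paths one at a time joins any two patterns in at most $b/2$ steps between neighbours.

By Edmonds' description of the matching polytope [5], the convex hull of the local matchings is given by $x\ge0$, $x(\delta(v))=1$ for $v\in N_e$, and $x(\delta(U))\ge1$ for odd $U\subseteq N_e$. (Odd sets containing a leaf give redundant inequalities; see [14].) By strictness, $1/r$ is relatively interior. So there is a strictly positive distribution $\mu^0$ on local matchings whose edge marginals are all $1/r$.

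Let $\mu^1$ be the distribution on local matchings given by Lemma 11. For $t\in[0,1]$, put $\mu^t=(1-t)\mu^0+t\mu^1$, and let $\nu^t$ be the induced distribution on $\Omega$. Distances between distributions are in total variation.

A *schedule* is a number $\tau>0$ together with distributions $\nu_0,\dots,\nu_m$ on $\Omega$ satisfying the following.

* **(S1)** All edge marginals of $\nu_0$ are $1/r$. Each $\nu_k$ is within $2\varepsilon$ of some $\nu^t$. The last one, $\nu_m$, is within $2\varepsilon$ of $\nu^1$ and is supported on $\Omega^+$.
* **(S2)** Each $\nu_k$ arises from $\nu_{k-1}$ by a *move* of mass $\tau$ from a pattern $\sigma$ to a neighbour $\sigma'$ with $\nu_{k-1}(\sigma')\ge\tau$.
* **(S3)** $\tau\le\varepsilon$ and $m\tau\le b$.

To construct one, choose strictly positive rational distributions $\alpha$ and $\beta$ within $\varepsilon$ of $\nu^0$ and $\nu^1$ respectively, such that all marginals of $\alpha$ are $1/r$. Let $n$ be a common denominator. Then $\beta-\alpha$ is a sum of at most $nb/2$ moves of mass $1/n$. Perform this list $u$ times with mass $\tau=1/(nu)$. For large $u$, we have $\tau\le\varepsilon$, and every intermediate vector has entries at least $\tau$ and is within $\varepsilon$ of the segment $[\alpha,\beta]$.

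Next, empty the patterns outside $\Omega^+$ in order of decreasing distance from $\Omega^+$, each into a closer neighbour. Only mass at most $\varepsilon$ is involved, and it travels at most $b/2$ steps. The result is a schedule.

Number the edges of $\delta(N_e)$. There are boundedly many possibilities for $(d(N_e),\Omega,\Omega^+)$. For each of them, compactness lets us choose $\alpha$ and $\beta$ from fixed finite sets. So boundedly many schedules suffice. After splitting $R$, we may assume that **all $e\in R$ have the same $\tau$ and the same bounded $m$**.

### 6.4 Running the schedules simultaneously

We use Eulerian orientations of parity subgraphs, an idea familiar from Jaeger's work on flows [8].

We maintain a vector $x\in\mathbb R^E$ with all vertex sums 1. For each $e$ we also maintain a distribution on its patterns, whose marginals agree with $x$ on $\delta(N_e)$. Initially $x=1/r$, each distribution is the $\nu_0$ of its schedule, and every $e$ is *active*. Put $\eta=\tau/T^2$. For $k=1,\dots,m$, perform the following step once with each connector $F$.

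Let $\ell$ be the index of $F$. For each active $e$, let $\sigma\to\sigma'$ be its $k$-th move. Local matchings with these two patterns give an alternating path through $N_e$ whose end edges form $\sigma\triangle\sigma'$. Extend it along the two corresponding routes to their vertices $z_{\ell-1}$. Lift the result to a walk $P_e$ in $H[\tilde Q_e]$, choosing the lift so that on $\delta(N_e)$ the vector $[P_e]$ is the indicator of $\sigma'$ minus that of $\sigma$.

Join the ends of each $P_e$ by an auxiliary edge. By (C2), these ends are also joined by a path in $F$. The symmetric difference of these paths, together with the auxiliary edges, has all degrees even. Decompose it into directed closed trails, and replace each auxiliary edge by $P_e$ or its reverse. For each resulting closed walk $P$, add $\eta[P]$ to $x$. Then update the distributions:

* If $P_e$ was traversed forwards, move mass $\eta$ from $\sigma$ to $\sigma'$.
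* If $P_e$ was traversed backwards, move mass $\eta$ from $\sigma'$ to $\sigma$, and make $e$ permanently inactive. This is possible by (S2).

At each step we branch into two cases: the chosen directions, and all of them reversed. Each active edge stays active in exactly one case. So there are at most $2^{mT^2}$ outcomes, and their final active sets partition $R$. These are the sets of Proposition 9. Fix an outcome, with final active set $S$.

The final distribution of each $e$ is within $3\varepsilon$ of some $\nu^t$. If $e\in S$, it equals $\nu_m$ and we take $t=1$. Sample a pattern from the final distribution, and then a local matching from $\mu^t$ conditioned on that pattern. If the pattern has $\nu^t$-probability zero, use any local matching with that pattern, containing $e$ if possible. Replace $x$ on $E(N_e)$ by the resulting marginals.

All vertex sums are still 1, and now $x_e=1$ for every $e\in S$. On the edges touching $N_e$, the vector $x$ is a convex combination of local matchings, and is within $3\varepsilon$ of the marginals of $\mu^t$.

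Call an edge *heavy* if it touches some $A^e$ with $e\in R$, and *light* otherwise. We claim that
$$x_g\ \ge\ \frac1r-6\varepsilon\ =\ \frac1{r+1}\qquad\text{for every light edge }g.\tag{3}$$
If $g$ touches some $N_e$, then $|x_g-1/r|\le5\varepsilon$ by Lemma 11. Otherwise $x_g$ changes in two ways.

* *Connectors.* By (C1), they contribute at most $6T\eta$ for each $k$. The total is at most $6b/T=\varepsilon$.
* *Routes.* The edge $g$ lies on at most one route, say with first edge $g_0$. A step changes $x_{g_0}$ and makes a route contribution to $x_g$ that is $0$, $1$ or $-1$ times this change. The factor depends only on $g$ and $\ell$. So $k$ completed moves contribute a multiple in $[-1,1]$ of the difference between the $g_0$-marginal of $\nu_k$ and $1/r$. This difference is at most $4\varepsilon$, by (S1) and Lemma 11. An unfinished move contributes at most $\tau\le\varepsilon$.

This proves (3).

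### 6.5 The odd cuts

**Lemma 12.** *If a bond of $G$ has an edge touching $A^e$ and at most $r+1$ light edges, then one of its sides lies in $N_e$.*

*Proof.* Since $2(r+1)\cdot3T<T^2$, by (C1) some connector contains no lift of an edge of the bond. Let $\ell$ be its index. By (C2), all $\ell$-th segments of $e$ lie on one side of the bond. Let $U$ be the other side.

The routes are edge-disjoint and consist of light edges. So at most $r+1$ edges of $\delta(N_e)$ have their inner end in $U$. Let $B$ be the component of $A^e\cup(U\cap N_e)$ containing $A^e$. An edge of $\delta(B)\setminus\delta(A^e)$ is either one of those $r+1$ edges or a light edge of the bond. Hence $d(B)\le\Phi(s_J)+2r+2$, and by (2) all neighbours of $B$ lie in $N_e$. Since $U$ is connected and meets $B$, it follows that $U\subseteq B$. ∎

We check that $x\in P(G)$. Consider an odd bond. If it has at least $r+1$ light edges, its $x$-value is at least 1 by (3). Suppose it has fewer. If it has a heavy edge, then by Lemma 12 it has a side in some $N_e$, so every local matching meets it. If it has no heavy edge, then it has at most $r$ edges, so by strictness it is some $\delta(v)$.

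Thus $x\in P(G)$ and $x=1$ on $S$. The edge $a$ touches no ball, so $x_a>0$ by (3). Some perfect matching in a convex decomposition of $x$ therefore contains $S\cup\{a\}$. This proves Proposition 9(a).

## 7. Proof of Proposition 9(b)

Keep the notation of Section 6. Let $W$ be a clear node of depth $h-L$, and let $M$ be a perfect matching with state $\sigma$ at $W$. Each $Z_e$ is contained in $W$ or disjoint from it. A clear node properly contained in $W$ contains no inner end of $\delta(W)$. In particular, no $Q_e$ contains one.

Suppose that $M$ cannot be changed inside $W$ to contain $S_W$. Delete from $G[W]$ the inner ends of $\sigma$ and the ends of the edges of $S_W$. The remaining graph has no perfect matching. By Tutte's theorem, it has a set $X_0$ whose removal leaves more than $|X_0|$ odd components. Choose $X_0$ minimal.

Let $X$ consist of $X_0$ and the deleted vertices. Let $\pi$ be the labelling of $W$ defined by $X$, with weight $w$ and with $c$ odd zero-components. Then
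$$\sum_{v\in W}\pi(v)<c+|\sigma|+2|S_W|.\tag{4}$$
If $C$ is an odd zero-component, no vertex of $W\setminus C$ has all its neighbours in $C$. Such a vertex would belong to $X_0$, and could be removed from $X_0$.

Let $D=\{g\in E(W):w(g)>0\}$. Call an edge of $D$ *marked* if it touches no $N_e$ with $e\in R$. Marked edges are light.

**Step 1. There are at most $L-2$ marked edges.**

Combining (1) and (4) gives
$$2x\bigl(E(X)\setminus S_W\bigr)+\sum_{C\text{ even}}x(\delta(C))+\sum_{C\text{ odd}}\bigl(x(\delta(C))-1\bigr)<3p,$$
where $C$ runs over the zero-components. All terms are nonnegative, and every marked edge occurs in one of them. It suffices to show that each term is at least its number of marked edges divided by $(r+1)(r+2)$. By (3), only the terms with $C$ odd need an argument.

Let $\delta(C)$ contain $u$ light edges, among them a marked edge $g$. If $u\ge r+2$, then
$$x(\delta(C))-1\ \ge\ \frac u{r+1}-1\ \ge\ \frac{u}{(r+1)(r+2)} .$$

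Suppose that $u\le r+1$. Let $K$ be the component of $G-C$ touched by $g$. Since $g$ is marked, Lemma 12 shows that the bond $\delta(K)$ has no heavy edge. So $d(K)\le r+1$. If $K$ were odd, strictness would make it a single vertex of $W$ with all its neighbours in $C$, which is excluded. Hence $G-C$ has an odd component other than $K$, and $x(\delta(C))-1\ge x_g\ge1/(r+1)$. This completes Step 1.

Call the lifts of the inner ends of $\delta(W)$ *terminals*. Call a bond of $H[\tilde W]$ *essential* if it consists of lifts of edges of $D$ and both its sides contain terminals.

**Step 2. No essential bond contains a lift of an edge of $S_W$.**

We first prove the following.

> $(*)$ If an essential bond contains a lift $\tilde g$ of an edge touching $N_{e'}$, where $e'\in R$, then it contains a lift of a marked edge of $E(Z_{e'})$.

Let $Q^\circ$ be the component of $H[\tilde Q_{e'}]$ containing $\tilde g$. By (C1) and (C2), a connector of index 1 joins all outer ends of $\delta(\tilde N_{e'})$ lying in $Q^\circ$. It does so within $\tilde Z_{e'}$, using edges that touch no $\tilde N_e$. If $(*)$ fails, none of these edges is in the bond, so all these outer ends lie on one side. The other side is connected and contains an end of $\tilde g$, so it lies in $\tilde N_{e'}$. It then contains no terminal, a contradiction. This proves $(*)$.

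Now suppose that an essential bond contains a lift $\tilde e$ of some $e\in S_W$. Let $Z$ be one of the $L-1$ clear nodes strictly between $Y_e$ and $W$, and let $Z^+$ be its parent.

Each side of the bond contains a path from an end of $\tilde e$ to a terminal. Both paths leave $\tilde Z$. As $Z$ is clear, they first do so into $\tilde Z^+\setminus\tilde Z$, within the same component of $H[\tilde Z^+]$. That component meets $\tilde Z^+\setminus\tilde Z$ in a connected set. So the bond contains a lift of some $g\in E(Z^+\setminus Z)$.

If $g$ is not marked, it touches some $N_{e'}$. The node $Z_{e'}$ has depth $h-1$, while $Z^+$ has depth at most $h-2$. Hence $Z_{e'}\subseteq Z^+\setminus Z$, and $(*)$ gives a marked edge there. In either case $E(Z^+\setminus Z)$ contains a marked edge. The $L-1$ sets $Z^+\setminus Z$ are disjoint, which contradicts Step 1.

**Step 3. The contradiction.**

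Obtain $H'$ from $H[\tilde W]$ by contracting all edges that are not lifts of edges of $D$. Given a block of $H'$, each terminal in its component attaches to the block at a unique vertex. If two terminals attach at different vertices, then every edge of the block lies in an essential bond. Indeed, in a block any edge lies in a bond separating two prescribed vertices.

Call the other blocks *closed*. Let $D_0$ be the set of edges of $D$ whose lifts lie in closed blocks. By the symmetry between the two sheets, this holds for both lifts or for neither. Step 2 gives $S_W\subseteq D_0$.

By part (a), there is a perfect matching $M^*\supseteq S_W$. The cycles of $M\triangle M^*$ lift to closed walks $P$ in $H$ such that $\sum[P]$ is the indicator of $M^*$ minus that of $M$. Their portions in $H[\tilde W]$ are closed walks or walks between terminals. In each closed block of $H'$, these portions therefore trace closed walks. So, for any function on $V(H')$, its increments along the traversed lifts of $D_0$ sum to zero.

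We apply this to two kinds of functions, both constant along contracted edges.

* The function $(v,0)\mapsto-\pi(v)$, $(v,1)\mapsto\pi(v)$ gives $w(M\cap D_0)=w(M^*\cap D_0)$.
* The indicator of $\tilde C$, for a zero-component $C$, shows that $|M\cap D_0\cap\delta(C)|$ and $|M^*\cap D_0\cap\delta(C)|$ have the same parity.

Consider the edge set $I=(M\cap(D\setminus D_0))\cup(M^*\cap D_0)$. By (1),
$$w(I)=w(M\cap D)=\sum_{v\in W}\pi(v)-|\sigma| .$$
For each odd zero-component $C$, the set $M\cap\delta(C)$ has odd size and lies in $D$. Hence $I$ meets $\delta(C)$. Also $I\supseteq S_W$. Therefore $w(I)\ge c+2|S_W|$, contradicting (4). This proves Proposition 9. ∎

## 8. Proof of Theorem 3

All perfect matchings containing $a$ have the same state at the root. By Lemma 8, boundedly many of them cover those edges of $\mathcal R(V\setminus\{v_0\})$ that lie in a perfect matching with $a$.

It remains to cover $\mathcal R(Y)$ for all far nodes $Y$. Number the types at each far node and choose a representative of each type. For each $j$ and $h$, apply Proposition 9 to the representatives of the $j$-th types at depth $h$. This gives sets $S_{j,h,i}$, where $j$ and $i$ are bounded.

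Let the *rank* of a node be the number of far nodes containing it, itself included. Consider the $j$-th type of a far node $Y$ of depth $h$, with representative in $S_{j,h,i}$. Give all its edges the colour
$$\begin{cases}(j,\ i,\ h)&\text{if }h\le L,\\ \bigl(j,\ i,\ h\bmod(L+1),\ \operatorname{rank}(Y)\bmod(L+1)\bigr)&\text{if }h>L.\end{cases}$$
There are boundedly many colours. We show that each colour class lies in a perfect matching containing $a$. No change inside a node affects $a$.

For a colour of the first kind, take the matching given by Proposition 9(a). Then apply Lemma 8 inside the relevant far nodes, which are pairwise disjoint.

For a colour of the second kind, start with any perfect matching containing $a$, and treat the relevant depths $h$ in increasing order. Consider the clear nodes $W$ of depth $h-L$ that contain a far node $Y$ of depth $h$ having a type of our colour. These nodes $W$ are pairwise disjoint. Inside each of them, insert the representatives by Proposition 9(b), and then their whole types by Lemma 8.

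We must check that no edge $f$ of our colour, treated at an earlier depth, is lost. Let $f\in\mathcal R(Y')$, where $Y'$ is far and has depth at most $h-L-1$. Suppose that $f\in E(W)$. Then $v(f)\in W\subsetneq Y'$, and the definition of $\mathcal R(Y')$ gives $\operatorname{rank}(W)=\operatorname{rank}(Y')$. Since $Y$ is far and all far nodes are clear,
$$1\le\operatorname{rank}(Y)-\operatorname{rank}(W)\le L .$$
So the ranks of $Y$ and $Y'$ differ modulo $L+1$, contrary to the choice of colours.

This proves Theorem 3, and with it Theorem 1. ∎

## References

1. C. Chekuri, F. B. Shepherd, Approximate integer decompositions for undirected network design problems, *SIAM J. Discrete Math.* 23 (2008), 163–177.
2. J. Chen, Y. Liu, S. Lu, An improved parameterized algorithm for the minimum node multiway cut problem, *Algorithmica* 55 (2009), 1–13.
3. M. Cygan et al., *Parameterized Algorithms*, Springer, 2015.
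4. M. Cygan, D. Lokshtanov, M. Pilipczuk, M. Pilipczuk, S. Saurabh, Minimum bisection is fixed-parameter tractable, *SIAM J. Comput.* 48 (2019), 417–450.
5. J. Edmonds, Maximum matching and a polyhedron with 0,1-vertices, *J. Res. Nat. Bur. Standards* 69B (1965), 125–130.
6. J.-L. Fouquet, J.-M. Vanherpe, On the perfect matching index of bridgeless cubic graphs, arXiv:0904.1296.
7. D. R. Fulkerson, Blocking and anti-blocking pairs of polyhedra, *Math. Programming* 1 (1971), 168–194.
8. F. Jaeger, Flows and generalized coloring theorems in graphs, *J. Combin. Theory Ser. B* 26 (1979), 205–216.
9. L. Jin, E. Steffen, Unions of 1-factors in $r$-graphs and overfull graphs, *J. Comb.* 11 (2020).
10. T. Kaiser, D. Král', S. Norine, Unions of perfect matchings in cubic graphs, in *Topics in Discrete Mathematics*, Springer, 2006, 225–230.
11. J. Karabáš, E. Máčajová, R. Nedela, M. Škoviera, Berge's conjecture for cubic graphs with small colouring defect, arXiv:2210.13234.
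12. J. Lai, D. Li, W. Yan, Covering dense $r$-graphs by perfect matchings, arXiv:2611.24019.
13. L. Lovász, On some connectivity properties of Eulerian graphs, *Acta Math. Acad. Sci. Hungar.* 28 (1976), 129–138.
14. L. Lovász, M. D. Plummer, *Matching Theory*, North-Holland, 1986.
15. E. Máčajová, M. Škoviera, Cubic graphs that cannot be covered with four perfect matchings, arXiv:2008.01398.
16. G. Mazzuoccolo, The equivalence of two conjectures of Berge and Fulkerson, *J. Graph Theory* 68 (2011), 125–128.
17. G. Mazzuoccolo, Covering a cubic graph with perfect matchings, arXiv:1111.1871.
18. D. Marx, Parameterized graph separation problems, *Theoret. Comput. Sci.* 351 (2006), 394–406.
19. P. D. Seymour, On multi-colourings of cubic graphs, and conjectures of Fulkerson and Tutte, *Proc. London Math. Soc.* 38 (1979), 423–460.
20. H. Zhou, X. Wang, Covering bridgeless claw-free cubic graphs with perfect matchings, arXiv:2610.01137.
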